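# Nontrivial forms of affine three-space and of the closed tridisc, and a non-linearizable automorphism of order four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every separable quadratic field extension splits infinitely many nontrivial forms of $\mathbb A^n$, for every $n\ge3$. In particular, $\mathbb A^3_{\mathbb C}$ has nontrivial real forms. The same construction gives a non-linearizable polynomial automorphism of $\mathbb C^3$ of order four and a non-linearizable involution of $\mathbb C^4$. We deduce that Ducros's theorem on tame forms of open polydiscs fails for closed polydiscs over every complete non-Archimedean field that has a nontrivial tame extension.

## 1. Introduction

### Previous results

Ducros [Du] proved that an analytic space over a complete non-Archimedean field is an open polydisc as soon as it becomes one over a finite tamely ramified extension. Schmidt [Sc] proved the analogue for the closed disc. Chapuis [Ch] proved it for closed polydiscs when the Galois action on the reduction is affine, and noted that he knew no example where this condition fails.

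The reduction of a closed unit polydisc is an affine space. The closed case therefore leads to two classical problems (see [Kr], [Gu]).

**The forms problem.** *If a $K$-variety becomes isomorphic to $\mathbb A^n$ over a separable extension, is it isomorphic to $\mathbb A^n_K$?*

The answer is yes for $n\le2$, by Kambayashi [Ka]. For $n=3$ in characteristic zero it is yes under additional hypotheses, such as the presence of an effective action of a positive-dimensional reductive group [KoR]; see also [DGL]. No nontrivial separable form was known in any dimension over any field. The problem is recorded as open in [Gu, §6] and, in December 2026, in [Gh].

**The linearization problem.** *Is every finite group of automorphisms of $\mathbb A^n_{\mathbb C}$ conjugate to a linear group?*

The answer is yes for $n\le2$. Following Schwarz [Sw], counterexamples with nonabelian groups were found in dimensions at least four, for instance $S_3$ acting on $\mathbb C^4$ [FM]. The recent counterexamples to cancellation [OAI], [ADWW] give cyclic counterexamples in dimensions at least five. On $\mathbb C^3$, every faithful action of an infinite reductive group is linearizable. Kraft and Russell [KrR] completed the proof of this and left the finite case open.

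### New results

We answer both problems negatively in dimension three, the smallest possible dimension.

**Theorem A.** *Let $K'/K$ be a separable field extension of degree $r\ge2$, with Galois closure $L$, and let $n\ge r+1$. There are infinitely many pairwise non-isomorphic affine $K$-varieties $X$ such that $X_L\cong\mathbb A^n_L$ and $X$ has no nontrivial action of $\mathbb G_{a,K}$. In particular, $X\not\cong\mathbb A^n_K$. For $K=\mathbb R$ and each $n\ge3$ there are uncountably many.*

Thus nontrivial separable forms of $\mathbb A^3$ exist over $\mathbb R$, $\mathbb Q$, $\mathbb C(t)$ and every finite field. Moreover, all separable forms of affine spaces over $K$ are trivial if and only if $K$ is separably closed.

**Theorem B.** *Let $k$ be a field and let $e\ge2$. Assume one of the following:*

1. *$n\ge3$, $4\mid e$, and $k$ contains a primitive $(e/2)$-th root of unity;*
2. *$n\ge e+2$, and $k$ contains a primitive $e$-th root of unity.*

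*Then $\mathbb A^n_k$ has an automorphism of order $e$ that is not conjugate to an affine automorphism, even over $\bar k$. For $k=\mathbb C$ there are uncountably many conjugacy classes of such automorphisms.*

The order-four example on $\mathbb A^3$ and the involution of $\mathbb A^4$ can therefore be defined over $\mathbb Q$.

**Theorem C.** *Let $K$ be a complete non-Archimedean field. Assume one of the following:*

1. *$L/K$ is unramified and Galois of degree $r\ge2$, and $n\ge r+1$.*
2. *$L=K(a^{1/e})$, where $e\ge2$ is invertible in the residue field, $K$ contains the $e$-th roots of unity, and $|a|^{1/e}$ has order $e$ modulo $|K^\times|$. Moreover, either $n\ge e+2$, or $4\mid e$ and $n\ge3$.*

*Then there is a $K$-affinoid space $X$, not isomorphic to a closed polydisc of any polyradius, such that $X_L$ is the closed unit polydisc of dimension $n$.*

*Consequently, all tamely ramified forms of closed polydiscs over $K$ are closed polydiscs if and only if $K$ has no nontrivial finite tamely ramified extension.*

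For example, the closed unit tridisc has a nontrivial unramified form over every $\mathbb Q_p$.

### The simplest example

In $\mathbb C[u_1,u_2,z]$ put
$$x=u_1u_2-z^4,\qquad \pi=x^2+1,\qquad z_1=z+\pi^6u_2^2,\qquad z_2=z+\pi^6u_1^2,$$
and let
$$A=\mathbb C\Big[x,\frac1{x+i},\,\pi^4u_2,\,z_1,\,\frac{z_1^4+x}{\pi^4u_2}\Big]\ \cap\ \mathbb C\Big[x,\frac1{x-i},\,\pi^4u_1,\,z_2,\,\frac{z_2^4+x}{\pi^4u_1}\Big].$$
Geometrically, we remove the two fibres $x=\pm i$ from $\mathbb A^3$ and glue them back differently. The Chinese remainder theorem shows that $A$ is still a polynomial ring.

The antilinear involution that exchanges $u_1,u_2$ and fixes $z$ preserves $A$. If the resulting real form were trivial, $u_1$ and $u_2$ would have equal degrees in some coordinate system of $A$. We prove that no such coordinate system exists.

The patching idea was suggested by Parimala's anisotropic quadratic spaces over the real affine plane [Pa]. The gluing uses automorphisms of Nagata's type. Our use of degree functions follows Makar-Limanov [ML]. Lemma 3.1 is a variant of the Shestakov–Umirbaev inequality [SU], and its proof in positive characteristic uses a Frobenius argument in the spirit of [HW].

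## 2. The construction

Fix integers
$$r\ge2,\qquad m\ge r^2,\qquad s\ge0,\qquad n=r+1+s.$$
The three-dimensional case is $r=2$, $s=0$.

Let $\Lambda$ be a domain. A *datum* over $\Lambda$ consists of units $\varepsilon_1,\dots,\varepsilon_r\in\Lambda^\times$ and nonconstant polynomials $f_1,\dots,f_r\in\Lambda[\tau]$ with unit leading coefficients, subject to two conditions:

- the $f_i$ are pairwise comaximal;
- $\Pi=f_1\cdots f_r$ is comaximal with $\tau\,d\Pi/d\tau$.

Over a field, these conditions say that the roots of $\Pi$ are simple and nonzero. Over a local ring they can be checked on the residue field.

In $S=\Lambda[u_1,\dots,u_r,z,y_1,\dots,y_s]$ put
$$x=u_1\cdots u_r-z^m,\qquad b=xy_1\cdots y_s,\qquad \pi_i=f_i(b),\qquad \pi=\Pi(b).$$
Set
$$R=\Lambda[x,y_1,\dots,y_s],\qquad R_i=R[\pi_j^{-1}:j\ne i],\qquad T=S[\pi^{-1}].$$
Define the following elements of $T$:
$$U_j=\pi^mu_j,\qquad Z=\pi^rz,\qquad V_i=\prod_{j\ne i}U_j,$$
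$$z_i=\frac{Z+\varepsilon_iV_i^2}{\pi^r},\qquad w_i=\frac{z_i^m+x}{V_i}.$$
Note that
$$U_1\cdots U_r=Z^m+\pi^{mr}x. \tag{1}$$
The algebra we study is
$$A=\bigcap_{i=1}^rA_i\subset T,\qquad\text{where}\quad A_i=R_i[\,U_j\ (j\ne i),\ z_i,\ w_i\,].$$

We have $Z=\pi^rz_i-\varepsilon_iV_i^2\in A_i$. Modulo $V_iA_i$, the right side of (1) equals $\pi^{mr}(z_i^m+x)=\pi^{mr}w_iV_i$. Hence $U_i\in A_i$ as well, and so
$$R[Z,U_1,\dots,U_r]\subset A. \tag{2}$$

Write $dy=dy_1\wedge\dots\wedge dy_s$ and
$$\omega=du_1\wedge\dots\wedge du_r\wedge dz\wedge dy.$$

**Proposition 2.1.** *The algebra $A$ is a polynomial ring in $n$ variables over $\Lambda$. We have $A[\pi^{-1}]=T$, and $\omega$ generates $\Omega^n_{A/\Lambda}$. The formation of $A$ commutes with base change along any homomorphism from $\Lambda$ to a domain.*

*Proof.* We use automorphisms of $\mathbb A^{r+1}$ over $R[\pi^{-1}]$. Denote its coordinates by $(\mathsf u_1,\dots,\mathsf u_r,\mathsf z)$, and put $\mathsf v_i=\prod_{j\ne i}\mathsf u_j$.

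For $\rho\in R$, let $E_i(\rho)$ fix $\mathsf u_j$ for $j\ne i$ and act on the other coordinates by
$$\mathsf z\mapsto\mathsf z+\rho\mathsf v_i^2,\qquad \mathsf u_i\mapsto\mathsf u_i+\frac{(\mathsf z+\rho\mathsf v_i^2)^m-\mathsf z^m}{\mathsf v_i}.$$
This is a polynomial automorphism over $R$, of degree at most $2m(r-1)$, with inverse $E_i(-\rho)$. Define diagonal automorphisms fixing $\mathsf z$ by
$$H_i:\quad \mathsf u_j\mapsto\pi^m\mathsf u_j\ \ (j\ne i),\qquad \mathsf u_i\mapsto\pi^{-m(r-1)}\mathsf u_i,$$
$$H:\quad \mathsf u_j\mapsto(\pi/\pi_j^r)^m\,\mathsf u_j\ \ (1\le j\le r).$$
All these maps preserve $\mathsf u_1\cdots\mathsf u_r-\mathsf z^m$.

Put
$$M=2m(r-1)-r,\qquad \Delta=(2m(r-1))^{r+1},\qquad Q=m(\Delta+r).$$
By the Chinese remainder theorem, choose $\rho_1,\dots,\rho_r\in R$ with
$$\rho_j\equiv\varepsilon_j\pi^M\pmod{\pi_j^Q},\qquad \rho_j\equiv0\pmod{\pi_i^Q}\quad(i\ne j).$$
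Set
$$\Phi_i=H_i\circ E_i(\varepsilon_i\pi^M),\qquad \Phi=H\circ E_1(\rho_1)\circ\dots\circ E_r(\rho_r).$$
Evaluate these maps at the point $(u_1,\dots,u_r,z)\in T^{r+1}$. The components of $\Phi_i(u,z)$ are exactly the listed generators of $A_i$ over $R_i$. Write $\Phi(u,z)=(\hat u_1,\dots,\hat u_r,\hat z)$ and $\hat A=R[\hat u,\hat z]$.

We claim that $\Phi\Phi_i^{-1}$ is an automorphism over $R_i$. We have
$$\Phi\Phi_i^{-1}=(HH_i^{-1})(H_i\Psi_iH_i^{-1}),\qquad \Psi_i=E_1(\rho_1)\cdots E_r(\rho_r)E_i(-\varepsilon_i\pi^M).$$
The diagonal entries of $HH_i^{-1}$ are $\pi_j^{-mr}$ for $j\ne i$, and $(\pi/\pi_i)^{mr}$. These are units of $R_i$.

The maps $\Psi_i^{\pm1}$ are defined over $R$, have degree at most $\Delta$, and are congruent to the identity modulo $\pi_i^Q$. Conjugation by $H_i$ multiplies each coefficient of $\Psi_i^{\pm1}-\mathrm{id}$ by a power of $\pi$ whose exponent is at least $-m\Delta-m(r-1)\ge-Q$. Thus $H_i\Psi_i^{\pm1}H_i^{-1}$ has coefficients in $R_i$. This proves the claim.

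It follows that $R_i[\hat u,\hat z]=A_i$. The elements $\pi/\pi_i$ generate the unit ideal of $R$, so
$$\hat A=\bigcap_iR_i[\hat u,\hat z]=A.$$
Since $\Phi$ is invertible over $R[\pi^{-1}]$, we get $A[\pi^{-1}]=T$. Since $x=\hat u_1\cdots\hat u_r-\hat z^m$, we get
$$A=\Lambda[\hat u_1,\dots,\hat u_r,\hat z,y_1,\dots,y_s].$$
These $n$ generators are algebraically independent because $A$ and $S$ have the same fraction field. The congruences defining the $\rho_j$ survive base change, which proves the assertion about base change.

Finally, let $(u',z')$ be any tuple of rational functions with all $u'_j\ne0$ and $u'_1\cdots u'_r-z'^m=x$. Then, for each $i$,
$$du'_1\wedge\dots\wedge du'_r\wedge dz'\wedge dy=\pm\bigwedge_{j\ne i}\frac{du'_j}{u'_j}\wedge dz'\wedge dx\wedge dy, \tag{3}$$
with a sign independent of the tuple. The right side is unchanged when $E_i(\rho)$ or $H$ is applied to the tuple. Hence $\omega=d\hat u_1\wedge\dots\wedge d\hat u_r\wedge d\hat z\wedge dy$. ∎

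## 3. A degree estimate

Let $k$ be algebraically closed and let $F/k$ be a function field of transcendence degree $n$. A *degree* on $F$ is a function
$$\delta=-c\,\mathrm{ord}_\Gamma,$$
where $c>0$ and $\Gamma$ is a prime divisor on a smooth variety with function field $F$. We put $\delta(0)=-\infty$. For a rational $n$-form $\psi$, define
$$\delta(\psi)=-c\,(\mathrm{ord}_\Gamma\psi+1).$$
Then $\delta(h\psi)=\delta(h)+\delta(\psi)$. A wedge of logarithmic differentials has at most a simple pole along $\Gamma$, so
$$\delta(dh_1\wedge\dots\wedge dh_n)\le\delta(h_1)+\dots+\delta(h_n). \tag{4}$$

We use two kinds of degrees.

**(D1)** Let $F$ be the function field of $Y\times\mathbb A^1$, with coordinate $g$ on $\mathbb A^1$. Then $\delta=\deg_g$ is a degree, and $\delta(\psi\wedge dg)=1$ for every nonzero rational top form $\psi$ on $Y$.

**(D2)** A weighted degree on $k(t_1,\dots,t_n)$, with rational weights not all zero, is a degree. It satisfies $\delta(dt_1\wedge\dots\wedge dt_n)=\sum\delta(t_i)$. This reduces to (D1) by a monomial change of variables.

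The next lemma bounds the cancellation that can occur among the terms of a polynomial.

**Lemma 3.1.** *Let $\delta$ be any degree on $F=k(t_1,\dots,t_n)$. Put*
$$\omega_t=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n},\qquad \lambda=-\delta(\omega_t).$$
*Let $F_0=k(t_{l+1},\dots,t_n)$, and let $P=\sum_Jc_Jt^J\in F_0[t_1,\dots,t_l]$ be nonzero of total degree at most $D$. Then*
$$\delta(c_Jt^J)\le\delta(P)+D\lambda\qquad\text{for every }J.$$

*Proof.* By (4), $\lambda\ge0$. Put $\mu(P)=\max_J\delta(c_Jt^J)$. We may assume $D\ge1$.

*Characteristic zero.* Let $\theta_i=t_i\,\partial/\partial t_i$. For $h\in F$ we have
$$\theta_i(h)\,\omega_t=\pm\,dh\wedge\bigwedge_{j\ne i}\frac{dt_j}{t_j}.$$
So (4) gives $\delta(\theta_ih)\le\delta(h)+\lambda$.

Let $J$ be lexicographically largest among the indices attaining $\mu(P)$, and put $\Theta=\prod_{i\le l}\binom{\theta_i}{J_i}$. This is a polynomial of degree $|J|\le D$ in the $\theta_i$, so $\delta(\Theta P)\le\delta(P)+D\lambda$. On the other hand,
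$$\Theta P=\sum_{I\ge J}\binom IJc_It^I,$$
where $I\ge J$ is meant componentwise. The term $I=J$ has degree $\mu(P)$, and every other term has smaller degree. Thus $\delta(\Theta P)=\mu(P)$, as required.

*Characteristic $p>0$.* Let $q=p^\nu$, and let $\mathcal C$ be the $\nu$-th iterate of the Cartier operator on rational $n$-forms [BK, §1.3]. It is additive and preserves regularity along $\Gamma$. It satisfies $\mathcal C(h^q\psi)=h\,\mathcal C(\psi)$. It sends $t^I\omega_t$ to $t^{I/q}\omega_t$ if $q$ divides every entry of $I$, and to $0$ otherwise.

Factoring out a $q$-th power shows that $\mathrm{ord}_\Gamma\,\mathcal C\psi\ge\lfloor(\mathrm{ord}_\Gamma\psi)/q\rfloor$. Therefore
$$\delta(\mathcal C\psi)\le\delta(\psi)/q.$$
Write $h\in F$ uniquely as $\sum_Ih_I^qt^I$, with $I\in\{0,\dots,q-1\}^n$. Since $\mathcal C(ht^{-I}\omega_t)=h_I\omega_t$, the last inequality gives
$$\delta(h_I^qt^I)\le\delta(h)+(q-1)\lambda.$$

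Suppose $h\in F_0[t_1,\dots,t_l]$ has total degree less than $q$. Then each term of $h$ is a sum of some of the $h_I^qt^I$. Hence $\mu(h)\le\delta(h)+(q-1)\lambda$.

Take $q>D$ and apply this to $h=P^j$, where $j=\lfloor(q-1)/D\rfloor$. Gauss's lemma gives $\mu(P^j)=j\mu(P)$, so
$$\mu(P)\le\delta(P)+\frac{q-1}{j}\,\lambda.$$
Now let $q\to\infty$. ∎

## 4. The obstruction

In this section $\Lambda=k$ is an algebraically closed field, and $F=\operatorname{Frac}A$.

By (1), every $h\in T$ has a unique expression
$$h=\sum_ac_aU^a,\qquad c_a\in R[\pi^{-1}][Z], \tag{5}$$
where $a$ ranges over the tuples in $\mathbb N^r$ with $\min_ja_j=0$. For $h\ne0$, let $N(h)$ be the largest value of $|a|=\sum a_j$ with $c_a\ne0$.

For each $i$, eliminating $U_i$ turns (5) into
$$h=\sum_ac_a\,(Z^m+\pi^{mr}x)^{a_i}\prod_{j\ne i}U_j^{a_j-a_i}. \tag{6}$$
The $n$ functions $U_j\ (j\ne i),Z,x,y_1,\dots,y_s$ generate $F$, so they are algebraically independent. Distinct tuples $a$ give distinct Laurent monomials in (6).

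We first bound the poles of the coefficients when $h$ lies in $A$.

**Lemma 4.1.** *If $0\ne h\in A$ and $N=N(h)$, then $\pi^{rN}c_a\in R[Z]$ for every $a$. In particular, $N(h)=0$ implies $h\in R[Z]$.*

*Proof.* The prime factors of $\pi$ in the factorial ring $R$ are the elements $b-\theta$, where $\theta$ is a root of $\Pi$. Each occurs once. Fix one of them, say dividing $\pi_i$, and let $O$ be the localization of $R$ at it. Then $O$ is a discrete valuation ring with uniformizer $\pi$, and $R_i\subset O$.

Let $\sigma$ be the least integer such that $\pi^\sigma c_a\in O[Z]$ for all $a$. It suffices to prove $\sigma\le rN$. We may assume $\sigma>0$.

Put $\mathcal L=O[U_j^{\pm1}:j\ne i]$ and $P=\pi^\sigma h$. By (6), $P$ lies in $\mathcal L[Z]$, and its reduction $\bar P$ modulo $\pi$ is nonzero. Expand
$$P=\sum_lP_l\,(Z+\varepsilon_iV_i^2)^l=\sum_lP_l\,\pi^{rl}z_i^l,\qquad P_l\in\mathcal L.$$
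Since $h\in A_i\subset\mathcal L[z_i]$, every $P_l\pi^{rl}$ lies in $\pi^\sigma\mathcal L$. Thus $\bar P_l=0$ whenever $rl<\sigma$. It follows that
$$(Z+\varepsilon_iV_i^2)^{\lceil\sigma/r\rceil}\quad\text{divides}\quad\bar P.$$

Fix $j\ne i$. Define the *width* of a nonzero Laurent polynomial to be its largest $U_j$-exponent minus its smallest. Width is additive on products. The polynomial $Z+\varepsilon_iV_i^2$ has width $2$, and by (6), $\bar P$ has width at most $2N$. Hence $\lceil\sigma/r\rceil\le N$. ∎

Call a degree $\delta$ on $F$ *balanced* if
$$\delta\ge0\ \text{ on }A\setminus\{0\},\qquad \delta(\omega)>0,\qquad \delta(u_1)=\dots=\delta(u_r).$$

**Theorem 4.2.** *If $\delta$ is balanced, then*
$$\delta(h)\ge r\,\delta(\omega)\qquad\text{for every }h\in A\setminus R[Z].$$

*Proof.* Put
$$\alpha=\delta(u_j),\qquad \zeta=\delta(z),\qquad \xi=\delta(x),\qquad \beta=\delta(b).$$
Since $\delta$ is nonnegative on $R\setminus\{0\}$ and $\deg\Pi\ge r$, we have
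$$0\le\xi\le\beta,\qquad \delta(\pi)\ge r\beta. \tag{7}$$

*Step 1.* We show that
$$\alpha-r\zeta\ge-\beta. \tag{8}$$
If $m\zeta\ne\xi$, the relation $u_1\cdots u_r=z^m+x$ gives
$$r\alpha=\max(m\zeta,\xi)\ge\max(m\zeta,0)\ge r^2\zeta,$$
and (8) follows.

If $m\zeta=\xi$, then $0\le\zeta\le\xi$ and $r\zeta\le\beta/r$. Applying (4) to $\omega$ gives
$$0<\delta(\omega)\le r\alpha+\zeta+(\beta-\xi)\le r\alpha+\beta.$$
So $\alpha-r\zeta\ge-2\beta/r\ge-\beta$.

*Step 2.* Take the coordinates
$$t=(U_1,\dots,U_{r-1},Z,x,y_1,\dots,y_s)$$
on $F$. By (3),
$$\omega=\pm\,\pi^{-r}\bigwedge_{j<r}\frac{dU_j}{U_j}\wedge dZ\wedge dx\wedge dy=\pm\,zb\,\omega_t. \tag{9}$$
The constant in Lemma 3.1 is therefore
$$\lambda=\zeta+\beta-\delta(\omega).$$

Let $h\in A\setminus R[Z]$ and $N=N(h)$. By Lemma 4.1, $N\ge1$. By (6) with $i=r$, the element $V_r^Nh$ is a polynomial in $U_1,\dots,U_{r-1}$ over $k(Z,x,y)$, of total degree at most $rN$. Its terms are the $V_r^Nc_aU^a$. Lemma 3.1 gives
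$$\delta(c_aU^a)\le\delta(h)+rN\lambda\qquad\text{for all }a. \tag{10}$$

*Step 3.* Choose $a$ with $|a|=N$ and $c_a\ne0$. By Lemma 4.1 and (2), $\pi^{rN}c_a$ lies in $A$, so its degree is nonnegative. Hence
$$\delta(c_aU^a)\ge N\big(\alpha+(m-r)\delta(\pi)\big).$$
Combine this with (10), and then use (7), (8) and $m-r\ge2$:
$$\begin{aligned}
\frac{\delta(h)}N&\ge(m-r)\delta(\pi)+(\alpha-r\zeta)-r\beta+r\delta(\omega)\\
&\ge2r\beta-\beta-r\beta+r\delta(\omega)\\
&\ge r\delta(\omega).
\end{aligned}$$
Since $N\ge1$ and $\delta(\omega)>0$, the theorem follows. ∎

**Corollary 4.3.** *There is no presentation $A=k[t_1,\dots,t_n]$ in which the rational functions $u_1,\dots,u_r$ all have the same total degree.*

*Proof.* In any such presentation, $\omega$ is a nonzero constant multiple of $dt_1\wedge\dots\wedge dt_n$, by Proposition 2.1. So the total degree is balanced, with $\delta(\omega)=n$. Each $t_i$ has degree $1<rn$, and hence lies in $R[Z]$. This is impossible, because $R[Z]$ has transcendence degree $s+2<n$. ∎

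By base change, Corollary 4.3 holds over every field.

**Corollary 4.4.** *Let $\varphi:A\to A[\tau]$ define a nontrivial $\mathbb G_a$-action. Put $\delta(h)=\deg_\tau\varphi(h)$, and extend $\delta$ to $F$. Then $\delta(u_1),\dots,\delta(u_r)$ are not all equal.*

*Proof.* Let $C$ be the ring of invariants. By the local slice theorem, which holds in every characteristic [Cr, §2], there are $0\ne c\in C$ and $g\in A$ with $\delta(g)>0$ such that $A[c^{-1}]$ is the polynomial ring $C[c^{-1}][g]$. Thus $C$ has transcendence degree $n-1$, and $\delta=\delta(g)\deg_g$.

Let $Y$ be a nonempty smooth affine open subset of $\operatorname{Spec}C[c^{-1}]$ with trivial canonical bundle. The form $\omega$ vanishes nowhere on $Y\times\mathbb A^1$, and all units there come from $Y$. So $\omega=\psi\wedge dg$ for a top form $\psi$ on $Y$. By (D1), $\delta(\omega)=\delta(g)>0$.

Suppose the $\delta(u_j)$ are all equal. Then $\delta$ is balanced, and Theorem 4.2 gives $C\subset R[Z]$. As $R[Z]$ has transcendence degree at most $n-1$, it is algebraic over $C$. Hence $\delta$ vanishes on $R[Z]\setminus\{0\}$. By (1) and (2), $\delta(U_j)=0$ for every $j$. But $U_j\in A\setminus R[Z]$, which contradicts Theorem 4.2. ∎

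### Distinguishing the examples

Say that a group $G$ acts on $A$ by *symmetries* if it acts on $T$ by ring automorphisms that:

- preserve $k$, $R$ and $A$, and fix $\pi$;
- multiply $z$ by scalars;
- permute the $u_j$ up to scalars, transitively on the indices.

The action on $k$ may be nontrivial. Every $G$-invariant degree takes the same value on all the $u_j$.

**Proposition 4.5.** *Let $A$ and $A'$ come from two data with the same $r,m,s$, and let $G$ act on both by symmetries. Suppose there is a $G$-equivariant $k$-algebra isomorphism $A\cong A'$. Then an affine transformation of $k$ carries the roots of $\Pi$ onto the roots of $\Pi'$.*

Here primes denote objects attached to the second datum.

*Proof.* Identify $A$ with $A'$. Let $\delta_0$ be the weighted degree with weight $m/r$ on $U_1,\dots,U_{r-1}$, weight $1$ on $Z$, and weight $0$ on $x,y_1,\dots,y_s$. By (6),
$$\delta_0\Big(\sum c_aU^a\Big)=\max_a\big(\deg_Zc_a+|a|\,m/r\big).$$
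So $\delta_0$ is $G$-invariant and nonnegative on $A\setminus\{0\}$. By (9), $\delta_0(\omega)=1$.

By Proposition 2.1, $\omega'\in k^\times\omega$. Hence $\delta_0$ is also balanced for the second datum. The elements $x,y_j,Z$ have degree at most $1<r$, so Theorem 4.2 gives $R[Z]\subset R'[Z']$. By symmetry, these two polynomial rings are equal.

Let $F_0$ be their fraction field. Localizing $A$ gives
$$F_0[U_1^{\pm1},\dots,U_{r-1}^{\pm1}]=F_0[U_1'^{\pm1},\dots,U_{r-1}'^{\pm1}].$$
Compare the unit groups. Up to factors in $F_0^\times$, the $U'_j$ with $j<r$ are monomials in $U_1,\dots,U_{r-1}$, with exponent matrix in $GL_{r-1}(\mathbb Z)$. Also, $dZ'\wedge dx'\wedge dy'$ is a nonzero constant multiple of $dZ\wedge dx\wedge dy$.

Comparing (9) for the two data now gives $(\pi/\pi')^r\in k^\times$. Thus $\Pi(b)$ and $\Pi'(b')$ agree up to a constant. By unique factorization, some $b'-\theta'$ is a constant multiple of some $b-\theta$. So $b'$ is an affine function of $b$, and this function matches the two sets of roots. ∎

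## 5. Proofs of Theorems A and B

### Proof of Theorem A

Take $m=r^2$ and $s=n-r-1$. Let $\iota_1,\dots,\iota_r$ be the $K$-embeddings of $K'$ into $L$.

For every $l\ge1$ there is a monic $f\in K'[\tau]$ of degree $l$ such that $\prod_i\iota_i(f)$ has simple nonzero roots:

- If $K$ is infinite, write $K'=K(\theta)$ and take $f=\prod_{j=1}^l(\tau-\theta-c_j)$ with general $c_j\in K$.
- If $K$ is finite, take a monic irreducible factor over $K'$ of an irreducible polynomial of degree $rl$ over $K$.

Use the datum $f_i=\iota_i(f)$, $\varepsilon_i=1$ over $L$.

The group $G=\operatorname{Gal}(L/K)$ permutes the indices transitively. Let it act semilinearly on $S$ by $g(u_i)=u_{gi}$, fixing $z$ and the $y_j$. It fixes $x$, $b$ and $\pi$, and it maps $A_i$ onto $A_{gi}$. So it preserves $A$. By Galois descent and Proposition 2.1,
$$X=\operatorname{Spec}A^G\qquad\text{satisfies}\qquad X_L=\operatorname{Spec}A\cong\mathbb A^n_L.$$

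Over $\bar K$, the group $\operatorname{Aut}(\bar K/K)$ acts on $A\otimes_L\bar K$ by symmetries. The degree attached to a $\mathbb G_a$-action defined over $K$ is invariant under this group, so it takes the same value on all the $u_j$. By Corollary 4.4, every such action is trivial.

By Proposition 4.5, different values of $l$ give non-isomorphic $K$-varieties. For $K=\mathbb R$, take $f=(\tau-i)(\tau-ci)$ with real $c>1$. The root sets $\{\pm i,\pm ci\}$ are pairwise affinely inequivalent. Indeed, an affine equivalence fixes their common barycentre $0$, and so preserves the ratio of the largest modulus to the smallest. This gives uncountably many real forms. ∎

The same construction answers [Gh, Question 2] negatively, even over a smooth complex curve.

**Corollary 5.1.** *There is an étale locally trivial $\mathbb A^3$-bundle over $\mathbb G_{m,\mathbb C}$ that is not trivial over any nonempty Zariski open subset.*

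*Proof.* Take $\Lambda=\mathbb C[v^{\pm1}]$, $r=2$, $m=4$, $s=0$, and the datum $f_1=\tau-v$, $f_2=\tau+v$, $\varepsilon_i=1$. Descend $A$ to $\mathbb C[v^{\pm2}]$ using the involution $v\mapsto-v$, $u_1\leftrightarrow u_2$. The result becomes trivial on an étale double cover. Its generic fibre is one of the nontrivial forms constructed above. ∎

### Proof of Theorem B

Put $g(\tau)=\tau-1$.

*Case 1.* Write $e=4l$, and let $\eta$ be a primitive $2l$-th root of unity. Take $r=2$, $m=4l+1$, $s=n-3$, and the datum
$$f_1=g(\tau^l),\qquad f_2=g(-\tau^l),\qquad \varepsilon_1=1,\qquad \varepsilon_2=\eta.$$
Define a $k$-automorphism $\gamma$ of $S$ by
$$\gamma(u_1)=u_2,\qquad \gamma(u_2)=\eta u_1,\qquad \gamma(z)=\eta z,\qquad \gamma(y_j)=y_j.$$
Its square multiplies $u_1,u_2,z$ by $\eta,\eta,\eta^2$, and its odd powers are not diagonal. So $\gamma$ has order $4l$.

Since $\eta^m=\eta$, we have $\gamma(x)=\eta x$ and $\gamma(b^l)=-b^l$. Thus $\gamma$ exchanges $\pi_1$ and $\pi_2$, and fixes $\pi$. From
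$$z_1=z+\pi^{-2}U_2^2,\qquad z_2=z+\eta\,\pi^{-2}U_1^2$$
we obtain
$$\gamma(z_1)=\eta z_2,\qquad \gamma(z_2)=\eta z_1,\qquad \gamma(w_1)=w_2,\qquad \gamma(w_2)=\eta w_1.$$
Hence $\gamma$ exchanges $A_1$ and $A_2$.

*Case 2.* Let $\eta$ be a primitive $e$-th root of unity. Take $r=e$, $m=e^2$, $s=n-e-1\ge1$, and the datum $f_i=g(\eta^i\tau)$, $\varepsilon_i=1$. Define
$$\gamma(u_i)=u_{i+1},\qquad \gamma(y_1)=\eta y_1,$$
with indices modulo $e$ and all other variables fixed. Then $\gamma$ has order $e$, fixes $x$ and $\pi$, and maps $A_i$ onto $A_{i+1}$.

In both cases, $\gamma$ restricts to an automorphism of the polynomial ring $A$. The restriction has order $e$ because $A[\pi^{-1}]=T$.

Suppose $\gamma$ were affine in some coordinate system of $A\otimes_k\bar k$. The total degree in these coordinates would then be $\gamma$-invariant, so all the $u_j$ would have the same degree. This contradicts Corollary 4.3.

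For $k=\mathbb C$, repeat the construction with $g=(\tau-1)(\tau-c)$ for real $c>1$. The roots of $\Pi$ have barycentre $0$, and the ratio of their largest modulus to their smallest determines $c$. By Proposition 4.5, the resulting automorphisms are pairwise non-conjugate. ∎

**Example 5.2.** For $n=3$ and $e=4$, we have $x=u_1u_2-z^5$ and $\pi=1-x^2$, with $M=8$ and $Q=5010$ in Proposition 2.1. Substituting this value of $x$ makes $\Phi$ a birational self-map of $\mathbb A^3_{\mathbb Q}$. Then
$$\Phi\circ(u_2,-u_1,-z)\circ\Phi^{-1}$$
is a polynomial automorphism of order four that is not linearizable over $\mathbb C$.

## 6. Proof of Theorem C

Let $\Lambda$ be the valuation ring of $L$, let $\kappa$ be its residue field, and let $G=\operatorname{Gal}(L/K)$. We first construct a datum over $\Lambda$ and a semilinear action of $G$ on $A$.

In case 1, $G$ is also the Galois group of the residue extension. Choose a polynomial over $\kappa$ as in the proof of Theorem A, and lift it to a monic $f\in\Lambda[\tau]$. Its conjugates, with $\varepsilon_i=1$, form a datum. The group $G$ acts on $A$ by the formulas in that proof.

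In case 2, $G$ is cyclic of order $e$ and acts trivially on $\kappa$. The datum and the automorphism $\gamma$ from the proof of Theorem B are defined over the valuation ring of $K$. Extend scalars to $\Lambda$, and let a generator $\sigma$ of $G$ act as $\sigma\otimes\gamma$.

In both cases, Proposition 2.1 gives $A=\Lambda[t_1,\dots,t_n]$ and identifies $A\otimes_\Lambda\kappa$ with the algebra $A_\kappa$ of the reduced datum. On its fraction field, $G$ permutes the $u_j$ transitively up to scalars.

The action extends to $L[t_1,\dots,t_n]$. It preserves the unit ball $A$ of the Gauss norm, so it is isometric. It therefore extends to the Tate algebra $\mathcal T=L\langle t_1,\dots,t_n\rangle$, whose reduction is $A_\kappa$.

The algebra $\mathcal T^G$ is $K$-affinoid [Be, Proposition 2.1.14(ii)], and $L\otimes_K\mathcal T^G=\mathcal T$ by Galois descent. Thus $X=\mathscr M(\mathcal T^G)$ becomes the closed unit polydisc over $L$.

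Suppose $X$ is a closed polydisc, with coordinates $T_1,\dots,T_n$. Its radii are the spectral norms of the $T_j$ in $\mathcal T$, so they have the form $|c_j|$ with $c_j\in L^\times$. The functions $T_j/c_j$ are then unit coordinates on $X_L$, and their reductions form a coordinate system of $A_\kappa$.

Since the $T_j$ are $G$-invariant, every element of $G$ multiplies each of these reductions by a scalar. The total degree in this coordinate system is therefore $G$-invariant, and takes the same value on all the $u_j$. This contradicts Corollary 4.3.

For the last assertion, suppose $K$ has a nontrivial finite tame extension $K_1$. If the residue field of $K$ is not separably closed, case 1 applies to some $L$. Otherwise $K_1/K$ is totally ramified, so $|K_1^\times|/|K^\times|$ has an element of prime order $e$, with $e$ invertible in the residue field. By Hensel's lemma, $K$ contains the $e$-th roots of unity, and case 2 applies. The converse is immediate. ∎

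## 7. Questions left open

We have not decided whether every involution of $\mathbb C^3$ is linearizable. We also do not know whether a field with no separable quadratic extension can have a nontrivial separable form of $\mathbb A^3$, or whether the forms in Theorem A are stably isomorphic to affine space.
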